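\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ot}{\tilde O}
\newcommand{\defeq}{\coloneqq}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Binary Classification in Polylogarithmic Depth\\ and Quasi-Polynomial Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

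\begin{document}
\maketitle

\begin{abstract}
We study the parallel time needed to train a classifier on linearly separable data with margin $\gamma$. The best known dimension-free depth is $\Ot(\gamma^{-2/3})$, which matches the number of matrix-vector queries needed to find a separating hyperplane. We show that no power of $1/\gamma$ is inherent once the classifier is not required to be a hyperplane. For every $1\le k\le\log(1/\gamma)$, we compute a succinct classifier that labels the whole dataset correctly in $\Ot(\gamma^{-1/k})$ depth and $\Ot(\gamma^{-O(k)}\nnz(\Phi))$ work, where $\Phi$ is the feature matrix. Consequently, large-margin halfspaces can be PAC learned in depth $\Ot(\gamma^{-c})$ with polynomial work for every constant $c>0$, and in polylogarithmic depth with quasi-polynomial work. This answers a question of Long and Servedio (2011), except that the number of processors is quasi-polynomial rather than polynomial in $1/\gamma$. The same method replaces the $\sqrt d$ in the depth of interior point methods by $d^{c}$ for classification in $d$ dimensions, and it learns any Boolean function of a constant number of large-margin halfspaces in polylogarithmic depth.
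\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the parallel complexity of training a binary classifier on linearly separable data. A \emph{labeled point} is a pair $(\phi,l)\in\R^d\times\{\pm1\}$. Writing $\B^d$ for the Euclidean unit ball, we say that a set $X$ of labeled points has \emph{margin} $\gamma\in(0,1/2]$ if there is a $w\in\B^d$ with
\begin{equation}\label{eq:margin}
\phi\in\B^d\quad\text{and}\quad l\langle w,\phi\rangle\ge\gamma\qquad\text{for all }(\phi,l)\in X .
\end{equation}
We consider both a fixed dataset and the distribution-free PAC model.

\begin{definition}[Classification and learning]\label{def:problem}
Let $X$ be an unknown set of labeled points. In the \emph{classification problem}, the input is a dataset $\cD=\{(\phi_i,l_i)\}_{i\in[n]}$ of points of $X$, and the output is a classifier $H:\R^d\to\{\pm1\}$ with $H(\phi_i)=l_i$ for all $i\in[n]$. In the \emph{learning problem}, the algorithm draws independent examples from an unknown distribution on $X$ and outputs $H$ with $\Pr[H(\phi)\ne l]\le\epsilon$. In both problems $H$ must be \emph{succinct}: it is given as a circuit of polylogarithmic depth whose size depends at most polylogarithmically on $n$ and $1/\epsilon$.
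\end{definition}

Succinctness rules out memorizing the dataset, and it rules out postponing the training until a prediction is requested.

The usual way to solve both problems is to find a separating hyperplane. The perceptron does so in $O(\gamma^{-2})$ sequential steps \cite{Nov62}. Long and Servedio \cite{LS13} reduced the parallel time to $\Ot(\gamma^{-1})$ and asked the following question, in which the hypothesis need not be a hyperplane.
\begin{quote}
\emph{Can a halfspace with margin $\gamma$ be learned in time $\polylog(d,1/\gamma,1/\epsilon)$ on $\poly(d,1/\gamma,1/\epsilon)$ processors?}
\end{quote}
The exponent stayed at $1$ until Karmarkar, O'Carroll, and Sidford \cite{KOS26b} lowered it to $2/3$. Since finding a hyperplane takes $\tilde\Theta(\gamma^{-2/3})$ matrix-vector queries \cite{KOS26a,KS25,WF26}, one might expect $2/3$ to be the final answer. We show that for Definition~\ref{def:problem} the exponent can be made arbitrarily small with polynomial work, and zero with quasi-polynomial work.

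\paragraph{Our results.}
We measure \emph{work} (the number of operations) and \emph{depth} (the number of sequential steps) in the real arithmetic model described in Section~\ref{sec:prelim}. Let $\Phi\in\R^{n\times d}$ be the matrix with rows $\phi_i^\top$. As in \cite{KOS26b}, $\nnz(\Phi)$ is its number of nonzero entries plus $n+d$. Each algorithm below is randomized and succeeds with probability at least $1-\delta$. The notation $\Ot(\cdot)$ hides factors polylogarithmic in $n$, $d$, $1/\gamma$, $1/\epsilon$, $1/\delta$, and the parameter $L$ defined below. All implied constants are absolute.

\begin{theorem}[Large-margin classification]\label{thm:margin}
Suppose that $X$ has margin $\gamma$, and let $1\le k\le\log(1/\gamma)$. The classification problem can be solved in
\[
\Ot\big(\gamma^{-O(k)}\nnz(\Phi)\big)\text{ work}\quad\text{and}\quad\Ot\big(\gamma^{-1/k}\big)\text{ depth}.
\]
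The learning problem can be solved in $\Ot(\gamma^{-O(k)}d/\epsilon)$ work and the same depth.
\end{theorem}

Constant $k$ gives polynomial work. The choice $k=\log(1/\gamma)$ gives polylogarithmic depth, with a factor $\gamma^{-O(\log(1/\gamma))}$ in the work. In particular, the question of Long and Servedio has a positive answer whenever $\gamma\ge2^{-O(\sqrt{\log d})}$; earlier algorithms give this for $\gamma\ge1/\polylog(d)$.

Theorem~\ref{thm:margin} follows from a result that allows exponentially small margins. For an integer $L\ge1$, call $X$ \emph{$L$-separable} if there is an affine function $f:\R^d\to\R$ with
\begin{equation}\label{eq:sep}
2^{-L}\le l f(\phi)\le1\qquad\text{for all }(\phi,l)\in X .
\end{equation}
Margin $\gamma$ implies this with $L=\lceil\log(1/\gamma)\rceil$. A threshold function on $\{0,1\}^d$ with integer weights of magnitude at most $U$ satisfies it with $L=O(\log(dU))$.

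\begin{theorem}[High-accuracy classification]\label{thm:high}
Suppose that $X$ is $L$-separable, $d\ge2$, and $1\le k\le\log d$. The classification problem can be solved in
\[
\Ot\big(d^{O(k)}L^{O(1)}\nnz(\Phi)\big)\text{ work}\quad\text{and}\quad\Ot\big(d^{1/k}L\big)\text{ depth}.
\]
The learning problem can be solved in $\Ot(d^{O(k)}L^{O(1)}/\epsilon)$ work and the same depth.
\end{theorem}

The algorithm makes no use of convexity, so it also handles labels that depend on several halfspaces.

\begin{theorem}[Functions of halfspaces]\label{thm:several}
Suppose that there are $w_1,\dots,w_s\in\B^d$ and $\Gamma:\{\pm1\}^s\to\{\pm1\}$ such that every $(\phi,l)\in X$ has $\phi\in\B^d$, $\min_j|\langle w_j,\phi\rangle|\ge\gamma$, and $l=\Gamma(\sign\langle w_1,\phi\rangle,\dots,\sign\langle w_s,\phi\rangle)$. For some $Q=(s/\gamma)^{O(s\log(2s)\log(1/\gamma))}$, the classification and learning problems can be solved in $\Ot(Q\nnz(\Phi))$ and $\Ot(Qd/\epsilon)$ work respectively, and $\Ot(s^{O(1)})$ depth.
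\end{theorem}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\small
\begin{tabular}{@{}llll@{}}
\toprule
Method & Depth & Work & Output\\
\midrule
Perceptron \cite{Nov62} & $\gamma^{-2}$ & $\gamma^{-2}\nnz(\Phi)$ & hyperplane\\
Acceleration \cite{Nes05,LS13} & $\gamma^{-1}$ & $\gamma^{-1}\nnz(\Phi)$ & hyperplane\\
Ball acceleration \cite{KOS26b} & $\gamma^{-2/3}$ & $\gamma^{-2/3}\nnz(\Phi)+\poly(1/\gamma)$ & hyperplane\\
Theorem~\ref{thm:margin} & $\gamma^{-1/k}$ & $\gamma^{-O(k)}\nnz(\Phi)$ & succinct circuit\\
Theorem~\ref{thm:margin}, $k=\log(1/\gamma)$ & $1$ & $\gamma^{-O(\log(1/\gamma))}\nnz(\Phi)$ & succinct circuit\\
\midrule
Interior point method \cite{LS14} & $\sqrt d\,L$ & $\poly(n,d,L)$ & hyperplane\\
Theorem~\ref{thm:high} & $d^{1/k}L$ & $d^{O(k)}L^{O(1)}\nnz(\Phi)$ & succinct circuit\\
\bottomrule
\end{tabular}
\caption{Bounds for the classification problem, omitting polylogarithmic factors.}\label{tab:compare}
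\end{table}

\paragraph{Depth.}
Table~\ref{tab:compare} compares our bounds with earlier ones. We know of no earlier algorithm for either problem with dimension-free depth $\gamma^{-2/3+\Omega(1)}$, even with quasi-polynomial work. For $L$-separable data, the interior point method of Lee and Sidford \cite{LS14} has depth $\Ot(\sqrt d\,L)$. Theorem~\ref{thm:high} reduces the exponent of $d$ to any positive constant with polynomial work, and it reaches depth $\Ot(L)$ with a factor $d^{O(\log d)}$ in the work.

\paragraph{Work and form of the output.}
The lower depth has two costs. First, our classifier is a majority vote of decision lists of polynomial threshold functions. We do not improve the depth of computing a separating \emph{hyperplane}, which is the problem solved in \cite{KOS26b}. Second, although the work is nearly linear in the input size, the work, the size of the classifier, and the number of examples all carry the factor $\gamma^{-O(k)}$. We have not optimized the constant in this exponent. For intersections of $s$ halfspaces, the factor $Q$ in Theorem~\ref{thm:several} matches the corresponding sequential bound of Klivans and Servedio \cite{KS08} up to the constant in the exponent.

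\paragraph{Lower bounds in restricted models.}
Several results suggest that classification is inherently sequential. Without a margin, finding a consistent halfspace is a P-complete problem, which is the obstacle to parallel learning studied by Vitter and Lin \cite{VL92}. Finding a large-margin hyperplane requires $\tilde\Omega(\gamma^{-2/3})$ matrix-vector queries, deterministically \cite{KS25} and with randomness \cite{WF26}. Boosting with a black-box weak learner needs $\poly(1/\gamma)$ rounds unless it makes a very large number of calls per round \cite{LS13,KL23,LWY24,CHL24}. These results do not apply here, because our algorithm reads the features directly and does not return a hyperplane.

\paragraph{Additional related work.}
Our ingredients have well-known antecedents. The polynomials in the analysis are of the kind Newman used for rational approximation \cite{New64}. Such polynomials were applied to threshold functions by Beigel, Reingold, and Spielman \cite{BRS95}, and combined with random projection \cite{AV06} for sequential learning in \cite{KS08}. Decision lists \cite{Riv87} that classify the points far from a hyperplane and recurse on the rest appear in noise-tolerant learning \cite{BFKV98,DGT19}; Lemma~\ref{lem:peel} is a variant of the thresholding argument of \cite{DGT19}. Our inner loop adapts spectral filtering from robust statistics \cite{DKKLMS16}, in the form of Dong, Hopkins, and Li \cite{DHL19} that treats all directions at once. Comparing the second moments of two classes is also a known way to extract features \cite{KM14}. Recent sequential algorithms for functions of halfspaces include \cite{APS26,PV26}. What is new here is the use of a \emph{multiplicative} gap between two squared polynomials to bound the number of filtering rounds.

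\paragraph{Paper organization.}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} explains the approach. Section~\ref{sec:boost} reduces both problems to building one decision list on a small sample. Section~\ref{sec:lists}, the core of the paper, builds that list. Section~\ref{sec:main} proves the three theorems, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.}
Logarithms are base $2$ unless written $\ln$, and $\sign(0)\defeq1$. Algorithms run on a parallel random access machine with exact real arithmetic, comparisons, and uniform random numbers in $[0,1]$. Adding $m$ numbers takes depth $O(\log m)$. Examples may be drawn in parallel, at $O(d)$ work each. Circuits have arithmetic and comparison gates and real constants. The parameters $\gamma$, $L$, and $s$ are known to the algorithm.

The \emph{advantage} of $h:\R^d\to\{\pm1\}$ under a distribution on labeled points is $\mathbb E[l\,h(\phi)]$, which equals one minus twice its error. Advantage on a sample refers to the uniform distribution on the sample.

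\paragraph{Matrix notation.}
For a symmetric matrix $G$, we write $G^\dagger$ for its pseudoinverse, $|G|$ for $(G^2)^{1/2}$, $\|G\|$ for its operator norm, and $\|G\|_q\defeq(\tr|G|^q)^{1/q}$ for its Schatten norm.

\paragraph{Decision lists.}
Fix a dimension $d'\ge1$ and a degree $r\ge1$. Let $\psi(x)\in\R^D$ be the vector of all monomials of degree at most $r$ in $x\in\R^{d'}$, so that $D=\binom{d'+r}{r}\le(d'+1)^r$.

\begin{definition}[Rules and lists]
A \emph{rule} is a polynomial $z(x)=\psi(x)^\top Z\psi(x)$ with $Z\in\R^{D\times D}$. It \emph{fires} at $x$ if $|z(x)|\ge1$. A \emph{list} is a sequence of rules. Its value at $x$ is $\sign z(x)$ for the first rule $z$ that fires, and is $1$ if none fires. We write $\cL(d',r,N)$ for the class of lists with $N$ rules.
\end{definition}

A list can be evaluated in $O(ND^2)$ work and $O(\log(ND))$ depth by evaluating all of its rules at once. The sets $\{z\ge1\}$ and $\{z\le-1\}$ are halfspaces in the $D^2$ entries of $\psi\psi^\top$. By Sauer's lemma, the number of labelings of any $m$ points by $\cL(d',r,N)$ is therefore at most
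\begin{equation}\label{eq:growth}
(m+1)^{2N(D^2+1)}\le(m+1)^{4ND^2}.
\end{equation}
We use two standard probabilistic facts.

\begin{fact}[Generalization \cite{VC71,BEHW89}]\label{fact:vc}
Suppose that a class of classifiers induces at most $\Pi$ labelings on any $2m$ points, and draw $m$ independent examples from a distribution.
\begin{enumerate}
\item[(a)] The probability that the empirical and true errors of some member differ by more than $\xi$ is at most $4\Pi\exp(-m\xi^2/8)$.
\item[(b)] If $m\ge8/\epsilon$, the probability that some member has empirical error $0$ and true error above $\epsilon$ is at most $2\Pi\cdot2^{-\epsilon m/2}$.
\end{enumerate}
\end{fact}

\begin{fact}[Random projection \cite{Ach03,AV06}]\label{fact:jl}
Let $J$ be uniform in $\{\pm1\}^{d'\times d}$, let $u,v\in\B^d$, and let $\eta\in(0,1)$. Then $|\frac1{d'}\langle Ju,Jv\rangle-\langle u,v\rangle|\le\eta$ except with probability at most $4\exp(-d'\eta^2/12)$.
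\end{fact}

\section{Technical overview}\label{sec:overview}

\subsection{Motivation}
Boosting turns advantage $\alpha$ into exact classification in $\Ot(\alpha^{-2})$ rounds. It therefore suffices to reach advantage much larger than $\gamma$ in low depth. First moments do not offer this: the function $f(x)=\langle w,x\rangle$ may have correlation only $\gamma$ with the labels.

Squares of polynomials in $f$ separate the classes far better. The function $(f+\sqrt\gamma)^2$ exceeds $(f-\sqrt\gamma)^2$ by a \emph{factor} $1+\Omega(\sqrt\gamma)$ at every positive point, and the reverse holds at every negative point. With $r$ geometrically spaced roots the factor becomes $1+\Omega(\gamma^{1/(2r)})$, which is bounded away from $1$ when $r=\log(1/\gamma)$. These polynomials take a very wide range of values, so they give no lower bound on the margin in the lifted space that would help an existing method. We need an algorithm whose depth is polynomial in the inverse of the multiplicative gap and only logarithmic in the range.

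\subsection{Balancing second moments}
Let $S$ be the set of points that no rule has classified yet. Suppose that for some polynomial $p$ of degree $r$, the sum of $p^2$ over the positive points of $S$ exceeds its sum over the negative points by more than an $\alpha$ fraction of the total. Then the labels have bias at least $\alpha$ on some level set $\{p^2\ge\lambda\}$. We can add a rule for that set and remove it from $S$.

Treating one polynomial at a time could take $D$ rounds or more. A matrix potential treats all of them together. After $O(\alpha^{-2}\log D)$ rounds, the remaining points are balanced with respect to \emph{every} square, on average over the rounds and up to an $O(\alpha)$ fraction of the initial mass of that square (Lemma~\ref{lem:balance}). The procedure normalizes by the second moment matrix of $S$, so the size of the coefficients of $p$ is irrelevant.

\subsection{Separable data cannot be balanced}
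The two squares built from $f$ are imbalanced at each point, and hence on every subset. If their gap is a sufficiently large multiple of $\alpha$, the imbalance can become small only if the procedure removes half of their mass. The algorithm never learns these squares, but every call halves their mass. After logarithmically many calls no point is left.

To obtain Theorem~\ref{thm:high}, the degree must not grow with $\log(1/\gamma)$. We place the roots just below the current maximum of $|f|$ on $S$, at ratio $\beta^2$ from each other. This gives gap $\beta$ on the points in that window. Each point below the window contributes only $O(\beta^{2r^2})$ to the mass, which is negligible on a sample of size $m$ when $\beta\approx m^{-1/(2r^2)}$. Hence logarithmically many calls halve the maximum of $|f|$. A sample of size $m=d^{O(r)}$ suffices for generalization, and then $\beta=d^{-O(1/r)}$.

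\section{Reducing classification to building a decision list}\label{sec:boost}

In this section we apply boosting by resampling \cite{FS97} and Occam's razor \cite{BEHW89}. The argument is standard, and we include it to account for work and depth. Let $C_0$ be a sufficiently large absolute constant.

\begin{definition}[Weak learner]\label{def:weak}
Let $\alpha\in(0,1)$, and let $d',r,N\ge1$ and $m\ge2$ be integers with
\begin{equation}\label{eq:samples}
m\ge C_0\,ND^2\alpha^{-2}\log m .
\end{equation}
A \emph{weak learner} for $X$ with these parameters has two parts. The first is a random matrix $J$, which is either the identity (with $d'=d$) or uniform in $\{\pm1\}^{d'\times d}$. The second is a deterministic procedure that maps $m$ labeled points in $\R^{d'}$ to a list in $\cL(d',r,N)$ in $m^{O(1)}$ work and $N\polylog(m)$ depth. For every sequence $(\phi_i,l_i)_{i\in[m]}$ of points of $X$, with probability at least $3/4$ over $J$, the list computed from the sample $(J\phi_i,l_i)_{i\in[m]}$ must have advantage at least $\alpha$ on that sample.
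\end{definition}

\begin{algorithm}[ht]
\caption{$\textsc{Boost}(\cD,\delta)$}\label{alg:boost}
\DontPrintSemicolon
$R\gets\lceil8\alpha^{-2}\ln(2n)\rceil$, \ $K\gets\lceil\log(2R/\delta)\rceil$, \ $\omega_i\gets1$ for $i\in[n]$\;
Draw independent copies $J_{t,j}$ of $J$ for $t\in[R]$ and $j\in[K]$\;
\For{$t=1,\dots,R$}{
\For{$j=1,\dots,K$ \textup{in parallel}}{
Draw $m$ independent indices $i\in[n]$ with probabilities proportional to $\omega_i$\;
$h_{t,j}\gets$ the list computed from the corresponding points $(J_{t,j}\phi_i,l_i)$\;}
$H_t\gets$ the function $\phi\mapsto h_{t,j}(J_{t,j}\phi)$ with the largest advantage on $\cD$ weighted by $\omega$\;
$\omega_i\gets\omega_i\,(1-\frac\alpha2\,l_iH_t(\phi_i))$ for $i\in[n]$\;}
\Return $H=\sign(H_1+\dots+H_R)$\;
\end{algorithm}

\begin{proposition}\label{prop:boost}
Given a weak learner for $X$, the classification problem can be solved in $\Ot(m^{O(1)}\nnz(\Phi))$ work and the learning problem in $\Ot(m^{O(1)}d/\epsilon)$ work, both in $\Ot(N\alpha^{-2})$ depth. The classifier has size $\Ot(md)$ and depth $\Ot(1)$. Here $\Ot(\cdot)$ also hides factors polylogarithmic in $m$.
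\end{proposition}

\begin{proof}
\emph{Classification.} Run Algorithm~\ref{alg:boost}. Fix a round $t$ and a trial $j$, and condition on the earlier rounds. With probability at least $3/4$, the list $h_{t,j}$ has advantage at least $\alpha$ on its sample. For each fixed $J_{t,j}$, apply Fact~\ref{fact:vc}(a) with $\xi=\alpha/4$. By \eqref{eq:growth}, the advantage of every list on the sample is within $\alpha/2$ of its weighted advantage on the projected dataset, except with probability
\[
4(2m+1)^{4ND^2}\exp(-m\alpha^2/128)\le1/4,
\]
where the inequality follows from \eqref{eq:samples}. So each trial reaches weighted advantage $\alpha/2$ with probability at least $1/2$. Except with probability $R2^{-K}\le\delta/2$, every $H_t$ reaches it.

In that event the final weights sum to at most $n(1-\alpha^2/4)^R$. A point misclassified by at least half of the $H_t$ has final weight at least $(1-\alpha^2/4)^{R/2}$. If such a point existed, we would have $1\le n\exp(-\alpha^2R/8)\le1/2$. Hence $H$ is correct on all of $\cD$.

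A trial projects the dataset in $O(d'\nnz(\Phi))$ work, samples using prefix sums, builds one list, and evaluates it in $O(nND^2)$ work. All steps other than building the list have depth $\Ot(1)$. The classifier has size $O(R(d'd+ND^2))$ and logarithmic depth. The stated bounds follow because $d'\le D$ and $ND^2\alpha^{-2}\le m$.

\emph{Learning.} Draw $n$ examples and run Algorithm~\ref{alg:boost} on them. Condition on the matrices $J_{t,j}$, which are independent of the examples. The output then lies in a fixed class, determined by one index $j$ and one list per round. This class induces at most $\Pi=(K(2n+1)^{4ND^2})^R$ labelings on $2n$ points, so $\log\Pi=O(m\log^2(nm/\delta))$. By Fact~\ref{fact:vc}(b), for a suitable $n=O(\frac m\epsilon\log^2\frac m{\epsilon\delta})$, every member consistent with the examples has error at most $\epsilon$, except with probability $\delta/2$. The work bound follows from $\nnz(\Phi)=O(nd)$.
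\end{proof}

\section{Building a decision list}\label{sec:lists}

Throughout this section we fix labeled points $(x_i,l_i)_{i\in[m]}$ in $\R^{d'}$, a degree $r\ge1$, and $\alpha\in(0,1)$. We write $\psi_i\defeq\psi(x_i)$. Sections~\ref{sec:peel} and~\ref{sec:balance} make no assumption on the labels. Separability enters in Section~\ref{sec:gap}.

\subsection{Peeling a level set}\label{sec:peel}

The basic step rescales a polynomial so that, as a rule, it has advantage $\alpha$ where it fires and little correlation with the labels elsewhere.

\begin{lemma}[Peeling]\label{lem:peel}
Given $S\subseteq[m]$ and real numbers $(z_i)_{i\in S}$, one can compute $\lambda\in(0,\infty]$ in $O(m^2)$ work and $O(\log m)$ depth such that $S'\defeq\{i\in S:|z_i|<\lambda\}$ satisfies
\begin{equation}\label{eq:peel}
\sum_{i\in S\setminus S'}l_i\sign z_i\ge\alpha\,|S\setminus S'|
\qquad\text{and}\qquad
\sum_{i\in S'}l_iz_i\le\alpha\sum_{i\in S'}|z_i| .
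\end{equation}
\end{lemma}

\begin{proof}
For $\tau\in(0,\infty]$ define $A(\tau)\defeq\sum_{i\in S:\,|z_i|\ge\tau}(l_i\sign z_i-\alpha)$. Every value of $A$ is attained at $\infty$ or at a nonzero $|z_i|$. Evaluate these candidates in parallel and let $\lambda$ be a maximizer. The first inequality is $A(\lambda)\ge A(\infty)=0$. The second holds because
\[
\sum_{i\in S'}(l_iz_i-\alpha|z_i|)=\sum_{i\in S'}|z_i|\,(l_i\sign z_i-\alpha)=\int_0^\lambda\big(A(\tau)-A(\lambda)\big)\,d\tau\le0 .\qedhere
\]
\end{proof}

\subsection{Balancing all squares at once}\label{sec:balance}

Algorithm~\ref{alg:balance} peels repeatedly. It chooses each polynomial as the gradient of a Schatten norm of the imbalance accumulated so far.

\begin{algorithm}[ht]
\caption{$\textsc{Balance}(S)$}\label{alg:balance}
\DontPrintSemicolon
$q\gets$ the smallest even integer that is at least $\log D$, \ $T\gets\lceil q/\alpha^2\rceil$\;
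$M\gets\sum_{i\in S}\psi_i\psi_i^\top$, \ $G_0\gets0$, \ $S_0\gets S$\;
\For{$t=1,\dots,T$}{
$z_t(x)\gets\psi(x)^\top(M^\dagger G_{t-1})^{q-1}M^\dagger\,\psi(x)$\;
Apply Lemma~\ref{lem:peel} to $S_{t-1}$ and the values $z_t(x_i)$, obtaining $\lambda_t$ and $S_t\subseteq S_{t-1}$\;
Append the rule $z_t/\lambda_t$ to the list (the zero rule if $\lambda_t=\infty$)\;
$G_t\gets G_{t-1}+\sum_{i\in S_t}l_i\psi_i\psi_i^\top$\;}
\Return $S_T$\;
\end{algorithm}

\begin{lemma}[Balancing]\label{lem:balance}
$\textsc{Balance}(S)$ runs in $T(mD)^{O(1)}$ work and $O(T\log^2(mD))$ depth. Let $\theta_i\defeq|\{t\in[T]:i\in S_t\}|/T$. Then every polynomial $p$ of degree at most $r$ satisfies
\begin{equation}\label{eq:balanced}
\Big|\sum_{i\in S}\theta_i\,l_i\,p(x_i)^2\Big|\le4\alpha\sum_{i\in S}p(x_i)^2 .
\end{equation}
\end{lemma}

\begin{proof}
The cost follows from Fact~\ref{fact:pinv}, repeated squaring, and Lemma~\ref{lem:peel}. For the analysis, let $E\defeq(M^\dagger)^{1/2}$ and define
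\[
v_i\defeq E\psi_i,\qquad B_t\defeq\sum_{i\in S_t}l_iv_iv_i^\top,\qquad\hat G_t\defeq EG_tE=B_1+\dots+B_t,\qquad a_t\defeq\|\hat G_t\|_q .
\]
The matrix $\sum_{i\in S}v_iv_i^\top$ is an orthogonal projection. Hence $\|B_t\|\le1$ and $\|B_t\|_q\le D^{1/q}\le2$.

We have $z_t(x_i)=v_i^\top\hat G_{t-1}^{\,q-1}v_i$. The second inequality in \eqref{eq:peel}, followed by H\"older's inequality, gives
\[
\tr\big(\hat G_{t-1}^{\,q-1}B_t\big)=\sum_{i\in S_t}l_iz_t(x_i)\le\alpha\sum_{i\in S}v_i^\top|\hat G_{t-1}|^{q-1}v_i\le\alpha\tr|\hat G_{t-1}|^{q-1}\le\alpha D^{1/q}a_{t-1}^{q-1}\le2\alpha\,a_{t-1}^{q-1}.
\]
By Fact~\ref{fact:smooth},
\[
a_t^2\le a_{t-1}^2+4\alpha\,a_{t-1}+4q\le(a_{t-1}+2\alpha)^2+4q .
\]
This also holds when $\hat G_{t-1}=0$, since then $a_t\le2$. Induction from $a_0=0$ yields $a_t\le2\alpha t+2\sqrt{qt}$. Because $T\ge q/\alpha^2$, we obtain $\|\hat G_T\|\le a_T\le4\alpha T$.

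Now write $p=\langle c,\psi\rangle$ and let $u\defeq M^{1/2}c$. For $i\in S$, the vector $\psi_i$ lies in the range of $M$, so $p(x_i)=\langle u,v_i\rangle$. The left side of \eqref{eq:balanced} is therefore $|u^\top\hat G_Tu|/T\le4\alpha\|u\|_2^2$, and $\|u\|_2^2=c^\top Mc=\sum_{i\in S}p(x_i)^2$.
\end{proof}

The next lemma turns a multiplicative gap into geometric progress. The polynomials in it appear only in the analysis.

\begin{lemma}[Progress]\label{lem:progress}
Let $W_+$ and $W_-$ be sums of squares of polynomials of degree at most $r$, and let $W\defeq W_++W_-$. Suppose that for some $\zeta\ge0$,
\begin{equation}\label{eq:gap}
l_i\big(W_+(x_i)-W_-(x_i)\big)\ge8\alpha\big(W(x_i)-\zeta\big)\qquad\text{for all }i\in S .
\end{equation}
Then the set $S'$ that remains after $j$ successive calls to $\textsc{Balance}$, starting from $S$, satisfies
\[
\sum_{i\in S'}W(x_i)\le2^{-j}\sum_{i\in S}W(x_i)+2\zeta m .
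\]
\end{lemma}

\begin{proof}
Consider one call. By \eqref{eq:gap}, and by \eqref{eq:balanced} applied to each square in $W_+$ and $W_-$,
\[
8\alpha\sum_{i\in S}\theta_i\big(W(x_i)-\zeta\big)\le\sum_{i\in S}\theta_il_i\big(W_+(x_i)-W_-(x_i)\big)\le4\alpha\sum_{i\in S}W(x_i).
\]
We have $W\ge0$, $0\le\theta_i\le1$, and $\theta_i=1$ on $S_T$. Hence $\sum_{i\in S_T}W(x_i)\le\frac12\sum_{i\in S}W(x_i)+\zeta m$. Condition \eqref{eq:gap} passes to subsets of $S$, so this bound can be iterated.
\end{proof}

\subsection{A multiplicative gap for separable data}\label{sec:gap}

We obtain $W_\pm$ by composing the unknown separator with the following polynomial.

\begin{lemma}\label{lem:poly}
Let $0<\beta\le1/16$, $g(t)\defeq\prod_{j=1}^r(t+\beta^{2j-1})$, and $V(t)\defeq g(t)^2+g(-t)^2$. For all $t\in[0,1]$:
\begin{enumerate}
\item[(a)] $V(t)\le8$, and $V(t)\ge4^{-r}$ if $t\ge1/2$;
\item[(b)] $g(t)^2-g(-t)^2\ge\beta\,\big(V(t)-8\beta^{2r^2}\big)$.
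\end{enumerate}
\end{lemma}

\begin{proof}
Comparing factors shows that $|g(-t)|\le g(t)$, so $V(t)\le2g(t)^2$. Also
\begin{equation}\label{eq:prod}
\prod_{j=1}^r(1+\beta^{2j-1})\le\exp\Big(\frac\beta{1-\beta^2}\Big)\le2 .
\end{equation}
Thus $t^r\le g(t)\le2$, which gives (a).

For (b), suppose first that $t\le\beta^{2r}$. Since $\sum_{j=1}^r(2j-1)=r^2$, inequality \eqref{eq:prod} gives
\[
g(t)\le\beta^{r^2}\prod_{j=1}^r\big(1+\beta^{2(r-j)+1}\big)\le2\beta^{r^2}.
\]
So the right side of (b) is at most zero, while the left side is at least zero.

Otherwise $t\in[\beta^{2j},\beta^{2j-2}]$ for some $j\in[r]$, that is, $t/\beta^{2j-1}\in[\beta,1/\beta]$. Let $\rho\defeq|g(-t)|/g(t)$. The $j$-th factor of $\rho$ is at most $\frac{1-\beta}{1+\beta}$ and the other factors are at most $1$. Therefore
\[
\frac{g(t)^2-g(-t)^2}{V(t)}=\frac{1-\rho^2}{1+\rho^2}\ge\frac{1-\rho}{1+\rho}\ge\beta .\qedhere
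\]
\end{proof}

\subsection{Putting it all together}

For an integer $P\ge1$, the procedure $\textsc{BuildList}(r,\alpha,P)$ starts from $S=[m]$ and an empty list, performs $S\gets\textsc{Balance}(S)$ exactly $P$ times, and returns the list. We say that it \emph{exhausts} the sample if $S$ is empty at the end.

\begin{lemma}\label{lem:build}
$\textsc{BuildList}(r,\alpha,P)$ returns a list with $N=PT=O(P\alpha^{-2}\log D)$ rules, in $N(mD)^{O(1)}$ work and $O(N\log^2(mD))$ depth. If it exhausts the sample, the list has advantage at least $\alpha$ on the sample.
\end{lemma}

\begin{proof}
The costs follow from Lemma~\ref{lem:balance}. Each rule removes exactly the indices $i$ for which it is the first rule to fire at $x_i$. If the sample is exhausted, these sets partition $[m]$. Sum the first inequality in \eqref{eq:peel} over the rules.
\end{proof}

\begin{proposition}\label{prop:exhaust}
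Suppose that the sample is $L$-separable and that $\alpha\le m^{-1/(2r^2)}/128$. Let $P_0\defeq\lceil2r+4+\log m\rceil$. Then $\textsc{BuildList}(r,\alpha,LP_0)$ exhausts the sample.
\end{proposition}

\begin{proof}
Let $f$ be as in \eqref{eq:sep}, and divide the calls to $\textsc{Balance}$ into $L$ blocks of $P_0$ calls. Consider a block that starts from a nonempty set $S$ and ends with $S'$. Let $F\defeq\max_{i\in S}|f(x_i)|$. We claim that $|f(x_i)|<F/2$ for all $i\in S'$.

Take $g$ and $V$ from Lemma~\ref{lem:poly} with $\beta\defeq8\alpha\le m^{-1/(2r^2)}/16$, and set $W_\pm(x)\defeq g(\pm f(x)/F)^2$. For $i\in S$, the number $t_i\defeq l_if(x_i)/F$ lies in $(0,1]$, and
\[
W(x_i)=V(t_i),\qquad l_i\big(W_+(x_i)-W_-(x_i)\big)=g(t_i)^2-g(-t_i)^2 .
\]
By Lemma~\ref{lem:poly}(b), condition \eqref{eq:gap} holds with $\zeta=8\beta^{2r^2}\le2^{3-8r^2}/m$. Lemmas~\ref{lem:progress} and~\ref{lem:poly}(a) then give
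\[
\sum_{i\in S'}V(t_i)\le8m\,2^{-P_0}+2^{4-8r^2}\le2^{-2r-1}+2^{4-8r^2}<4^{-r},
\]
where the last step uses $8r^2-2r>5$. By Lemma~\ref{lem:poly}(a), no $i\in S'$ has $t_i\ge1/2$. This proves the claim.

Initially $|f(x_i)|\le1$ for all $i$. An index that survived all $L$ blocks would have $|f(x_i)|<2^{-L}$, contradicting \eqref{eq:sep}.
\end{proof}

\section{Main results}\label{sec:main}

We now choose parameters for which $\textsc{BuildList}$ is a weak learner. Condition \eqref{eq:samples} implies $N,D\le m$, so Lemma~\ref{lem:build} supplies the work and depth required by Definition~\ref{def:weak}. In each case it remains to verify \eqref{eq:samples} and to show that the sample is exhausted with probability at least $3/4$.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $J$ be the identity. For a sufficiently large absolute constant $c\ge20$, set
\begin{equation}\label{eq:params}
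r\defeq\Big\lceil ck+\frac{\log L}{\log d}\Big\rceil,\qquad m\defeq d^{10r},\qquad P\defeq L\lceil2r+4+\log m\rceil .
\end{equation}
Let $\alpha$ be the largest power of two not exceeding $m^{-1/(2r^2)}/128=d^{-5/r}/128$. Every sample from $X$ is $L$-separable, so it is exhausted by Proposition~\ref{prop:exhaust}.

These choices give
\[
D\le d^{2r}=m^{1/5},\qquad L\le d^r=m^{1/10},\qquad\alpha^{-4}=O(d^{20/r})=O(d^{1/k})=O(m^{1/10}).
\]
Since $r\le\log m$, we have $N=O(L\alpha^{-2}\log^2m)$. Hence $ND^2\alpha^{-2}\log m=O(m^{3/5}\log^3m)$, with an implied constant independent of $c$. As $m\ge2^{10c}$, condition \eqref{eq:samples} holds when $c$ is large enough.

Finally, $m=d^{O(k)}L^{O(1)}$ and $\log m=O(\log^2d+\log L)$. Proposition~\ref{prop:boost} gives the stated work and depth $\Ot(N\alpha^{-2})=\Ot(L\alpha^{-4})=\Ot(d^{1/k}L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:margin}]
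Let $d'\defeq\lceil C\gamma^{-3}\rceil$ for a sufficiently large absolute constant $C$, let $J$ be uniform in $\{\pm1\}^{d'\times d}$, and let $L\defeq\lceil\log(3/\gamma)\rceil$. Choose $r,m,P,\alpha$ as in the previous proof, with $(d',3k)$ in place of $(d,k)$. This is allowed because $3k\le\log d'$, and \eqref{eq:samples} holds as before. Since $L\le d'$, we have $r=O(k)$. Thus $m=\gamma^{-O(k)}$, and $\log m=O(\log^2d')$ with an implied constant independent of $C$.

Fix $m$ points of $X$, and let $w$ be as in \eqref{eq:margin}. By Fact~\ref{fact:jl}, all of them satisfy $|\frac1{d'}\langle Jw,J\phi_i\rangle-\langle w,\phi_i\rangle|\le\gamma/2$ except with probability $4m\exp(-d'\gamma^2/48)$. Because $d'\gamma^2\ge(d')^{1/3}$, this probability is at most $1/4$ when $C$ is large enough. In the good event, $f(x)\defeq\frac2{3d'}\langle Jw,x\rangle$ satisfies $\gamma/3\le l_if(J\phi_i)\le1$ for all $i$. The projected sample is then $L$-separable, so it is exhausted by Proposition~\ref{prop:exhaust}. Proposition~\ref{prop:boost} gives the stated work and depth $\Ot((d')^{1/(3k)}L)=\Ot(\gamma^{-1/k})$.
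\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
For a sufficiently large absolute constant $C$, set
\begin{gather*}
d'\defeq\lceil C(s/\gamma)^3\rceil,\qquad L\defeq\lceil\log(3/\gamma)\rceil,\qquad b\defeq\lceil\log(4s)\rceil,\qquad r\defeq sLb,\\
m\defeq(d')^{10r},\qquad\alpha\defeq1/16,\qquad P\defeq2Lr+3r+\lceil\log m\rceil+1 .
\end{gather*}
Let $J$ be uniform in $\{\pm1\}^{d'\times d}$. We have $D\le m^{1/5}$ and $N=O(\log^3m)$, so \eqref{eq:samples} holds when $C$ is large enough.

Fix $m$ points of $X$. Let $x_i\defeq J\phi_i$ and $f_j(x)\defeq\frac2{3d'}\langle Jw_j,x\rangle$. By Fact~\ref{fact:jl}, except with probability $4sm\exp(-d'\gamma^2/48)$,
\[
2^{-L}\le|f_j(x_i)|\le1\quad\text{and}\quad\sign f_j(x_i)=\sign\langle w_j,\phi_i\rangle\qquad\text{for all }i,j .
\]
The failure probability is at most $1/4$ for large $C$, since $d'\gamma^2\ge s^2(d')^{1/3}$ and $\log(sm)=O(s^2\log^2d')$. Condition on the good event.

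Let $g(t)\defeq\prod_{a=1}^L(t+2^{-a})^b$. Every $t\in[2^{-L},1]$ lies in $[2^{-a},2^{1-a}]$ for some $a\in[L]$, and then $|t-2^{-a}|\le(t+2^{-a})/3$. Hence $g(-t)^2\le9^{-b}g(t)^2\le g(t)^2/(4s)$. For $\sigma\in\{\pm1\}^s$, define a polynomial $p_\sigma$ of degree at most $r$ and two sums of squares by
\[
p_\sigma(x)\defeq\prod_{j=1}^sg(\sigma_jf_j(x)),\qquad W_\pm\defeq\sum_{\sigma:\,\Gamma(\sigma)=\pm1}p_\sigma^2 .
\]
Fix $i$, and let $\sigma$ be the vector of signs of $f_1(x_i),\dots,f_s(x_i)$. Then
\[
W(x_i)=\prod_{j=1}^s\big(g(f_j(x_i))^2+g(-f_j(x_i))^2\big)\le\Big(1+\frac1{4s}\Big)^sp_\sigma(x_i)^2\le\frac43\,p_\sigma(x_i)^2 .
\]
Since $\Gamma(\sigma)=l_i$, it follows that $l_i(W_+(x_i)-W_-(x_i))\ge2p_\sigma(x_i)^2-W(x_i)\ge W(x_i)/2$. This is \eqref{eq:gap} with $\zeta=0$.

Each of the $r$ linear factors of $p_\sigma(x_i)$ lies in $[2^{-L},2]$, so $2^{-2Lr}\le W(x_i)\le8^r$. By Lemma~\ref{lem:progress}, after $P$ calls the sum of $W$ over the remaining points is at most $2^{-P}8^rm<2^{-2Lr}$. So the sample is exhausted. Proposition~\ref{prop:boost} completes the proof with $Q=m^{O(1)}$, because $\log m=\Ot(s^2)$.
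\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that training a classifier on large-margin data does not require depth polynomial in $1/\gamma$. The main remaining question is whether polylogarithmic depth and polynomial work can be achieved together for all $\gamma$, which would settle the question of \cite{LS13} in full. Our quasi-polynomial factor comes from lifting to degree about $\log(1/\gamma)$. That is the degree needed to approximate the sign function by a rational function \cite{New64}, so removing the factor seems to call for a different idea. It would already be interesting to reach polylogarithmic depth from $\poly(1/\gamma,1/\epsilon)$ examples. Our results also leave open whether a separating hyperplane itself can be found in depth $\gamma^{-2/3+\Omega(1)}$ with polynomial work.

\appendix

\section{Linear algebraic properties}

\begin{fact}\label{fact:pinv}
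The pseudoinverse of a symmetric $M\in\R^{D\times D}$ can be computed in $D^{O(1)}$ work and $O(\log^2D)$ depth.
\end{fact}

\begin{proof}
The characteristic polynomial of $M$ can be computed within these bounds \cite{Ber84}. Write it as $t^j(c_0+c_1t+c_2t^2+\cdots)$ with $c_0\ne0$, and let $\pi(t)\defeq-(c_1+c_2t+\cdots)/c_0$. Every nonzero eigenvalue $\lambda$ of $M$ satisfies $\pi(\lambda)=1/\lambda$. Hence $M^\dagger=M\pi(M)^2$, and the required powers of $M$ can be computed in parallel by repeated squaring.
\end{proof}

\begin{fact}\label{fact:smooth}
Let $q\ge2$ be an even integer, and let $G\ne0$ and $B$ be symmetric matrices. Then
\[
\|G+B\|_q^2\le\|G\|_q^2+2\|G\|_q^{2-q}\tr(G^{q-1}B)+(q-1)\|B\|_q^2 .
\]
\end{fact}

\begin{proof}
The smoothness inequality of Ball, Carlen, and Lieb \cite{BCL94} gives, for $q\ge2$ and all matrices $U,Y$,
\[
\tfrac12\big(\|U+Y\|_q^2+\|U-Y\|_q^2\big)\le\|U\|_q^2+(q-1)\|Y\|_q^2 .
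\]
So the continuous function $\varphi(t)\defeq\|G+tB\|_q^2-(q-1)t^2\|B\|_q^2$ is midpoint concave, and hence concave. Since $\|G+tB\|_q^2=(\tr(G+tB)^q)^{2/q}$, we have $\varphi'(0)=2\|G\|_q^{2-q}\tr(G^{q-1}B)$. The claim is the inequality $\varphi(1)\le\varphi(0)+\varphi'(0)$.
\end{proof}

\end{document}
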